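\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Nul}
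\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spanop}{span}

\title[Morse index and limiting normals]{Morse index, limiting normals, and ends of immersed minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for every $n\ge3$, the catenoid is the only complete minimal immersion $\Sigma^n\to\R^{n+1}$ with finite total curvature and Morse index one. Neither embeddedness nor two-sidedness is assumed. The main step is the inequality $\Ind(\Sigma)\ge\min\{\rho,n\}$ for nonflat $\Sigma$, where $\rho$ is the dimension of the span of the limiting normals. It follows from an exact energy identity for spinor-valued variations and a count of harmonic spinors with prescribed limits. We also show that $\Ind(\Sigma)\ge(b_1+k-1)/(2n-1)$ if $\Sigma$ has $k$ ends, one of which has nonzero flux. The embedded case of the classification is due to Chodosh and Gianocca.
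\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
Complete minimal hypersurfaces of Morse index one are the simplest unstable ones, and they model the necks that can form in one-parameter min-max constructions. In $\R^3$ they are completely understood. L\'opez and Ros \cite{LR89} proved that the two-sided examples are the catenoid and Enneper's surface. One-sided surfaces of index zero were excluded by Ros \cite{Ros06}, and those of index one by Chodosh and Maximo \cite{CM23}. In higher dimensions the catenoid still has index one, by Tam and Zhou \cite{TZ09}. The problem is whether it is the only such immersion with finite total curvature.

By a theorem of Schoen \cite{Sch83}, it is enough to show that there are two ends. Li and Wang \cite{LW02} used harmonic functions to prove that finite index implies finitely many ends. C.~Li \cite{Li17} tested the second variation with the components of $N\wedge\omega$, where $N$ is the unit normal and $\omega$ is a harmonic one-form, following Savo \cite{Savo10} and Ambrozio, Carlotto, and Sharp \cite{ACS18}. For a two-sided hypersurface in $\R^{n+1}$ with finite total curvature, $k$ ends, and first Betti number $b_1$, he obtained
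\begin{equation}\label{eq:li}
\Ind(\Sigma)+\Nul(\Sigma)\ge\frac{2}{n(n+1)}\,(b_1+k-1).
\end{equation}
Even without the nullity, this allows about $n^2/2$ ends in index one.

\emph{For embedded hypersurfaces, the classification was recently proved by Chodosh and Gianocca \cite{CG26}.} J.~Li \cite{Li26} developed their ideas into an estimate for the index of an embedded hypersurface in terms of $b_1$ and $k$. To our knowledge, embeddedness has been removed from the classification only in special dimensions: see \cite[Theorem~10.1]{CG26} and its $\mathrm{Spin}(7)$ analogue for two-sided immersions in $\R^8$ in \cite{Li26}. Here we treat all immersions in all dimensions.

Our starting point is the scheme used by Batista and Martins \cite{BM26} for surfaces with noncompact free boundary, which builds on \cite{Ros06,CM23}. They count solutions of a first-order system with prescribed behavior at the ends by the Riemann--Roch theorem. An exact energy identity and a fixed compactly supported negative space then reduce the index estimate to a space of exceptional solutions, which is controlled by looking at a single end. We apply this scheme twice, first to a Dirac operator and then to vector-valued harmonic one-forms.

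Throughout, $n\ge3$ and $\Sigma^n$ is connected and has no boundary. Finite total curvature means $\int_\Sigma|A|^n<\infty$. The index refers to compactly supported sections of the normal bundle, so it is also defined for one-sided immersions.

\begin{theoremA}
Let $F:\Sigma^n\to\R^{n+1}$ be a complete minimal immersion with finite total curvature, one-sided or two-sided. Then $\Ind(\Sigma)=1$ if and only if $F$ is an embedding onto a catenoid.
\end{theoremA}

For two-sided immersions in $\R^4$ and $\R^5$, finite index implies finite total curvature \cite{CL24,CLMS24}. In particular, the catenoid is the only complete two-sided minimal immersion of index one in $\R^5$.

Under the hypotheses of Theorem~A, the ends are asymptotic to hyperplanes, with unit normals $\nu_1,\ldots,\nu_k$. Put
\[
\rho=\dim\spanop\{\nu_1,\ldots,\nu_k\}.
\]
Embeddedness forces $\rho=1$, and this matters for the following reason. A sharp count requires harmonic forms that do not decay, and the limits of the resulting test functions must be removed by subtracting bounded Jacobi fields. When the ends are parallel, the dilation field does this for $n$ additional forms. For general normals these forms are not available. The next result shows that the difficulty does not arise in index one.

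\begin{theoremB}
Let $F:\Sigma^n\to\R^{n+1}$ be a complete nonflat minimal immersion with finite total curvature. Then
\[
\Ind(\Sigma)\ge\min\{\rho,n\}.
\]
\end{theoremB}

The proof uses the hypersurface Dirac operator $D$ of Witten \cite{Wit81}; see also \cite{Bar98}. Its Weitzenb\"ock formula can be rearranged into the identity
\[
Q(N\cdot\xi,N\cdot\xi)=2\int_\Sigma|D\xi|^2-\int_\Sigma|d\xi|^2
\]
for the Jacobi quadratic form $Q$. Thus every nonconstant harmonic spinor of finite energy is a negative direction. Each end contributes as many harmonic spinors as a spinor has components, so the size of the spinor module cancels from the count.

The same cancellation improves the coefficient in \eqref{eq:li} from order $n^{-2}$ to order $n^{-1}$. Recall that a Hadamard matrix is a square matrix with entries $\pm1$ and orthogonal columns. An end is called \emph{catenoidal} if its flux is nonzero. We will see that a nonflat $\Sigma$ has such an end whenever $\rho\le n$, and in particular whenever it is embedded.

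\begin{theoremC}
Under the assumptions of Theorem~B, suppose that some end is catenoidal. Let $h\ge n+1$ be the order of a Hadamard matrix. Then
\begin{equation}\label{eq:linear}
\Ind(\Sigma)\ge\frac{b_1+k-1}{h-1},
\qquad\text{and}\qquad
\Ind(\Sigma)\ge\frac{b_1+k+n-2}{h-1}\quad\text{if }\rho=1.
\end{equation}
If $h=n+1$, then
\begin{equation}\label{eq:perfect}
\Ind(\Sigma)\ge\min\{\rho,n\}+\frac{b_1+k-2}{n}.
\end{equation}
\end{theoremC}

Every power of two is the order of a Hadamard matrix, so one can always take $h-1\le2n-1$.

Two parts of the paper are close to earlier work. First, once the ends are known to be parallel, we are in the situation that embeddedness provides in \cite{CG26}. We claim no novelty for that last step of Theorem~A, and prove it in full because the embedded statement does not cover immersions. Second, in $\R^4$ and $\R^8$ the estimate \eqref{eq:perfect} can also be obtained from the quaternionic and octonionic cross products; for these dimensions compare \cite{CG26,Li26}.

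\textbf{Plan of the paper.} Sections~\ref{sec:setting} and~\ref{sec:jacobi} describe the ends and enlarge the space of admissible variations without changing the index. Section~\ref{sec:spinors} contains the spinorial identity and the proof of Theorem~B. Sections~\ref{sec:forms} and~\ref{sec:exceptional} give the energy identity for vector-valued one-forms and determine its exceptional space. Theorems~C and~A are proved in Section~\ref{sec:index}, and Section~\ref{sec:scope} discusses the hypotheses.

\section{Variational setting and structure of the ends}\label{sec:setting}
From now on, $F$ is a complete nonflat minimal immersion with finite total curvature. We write $x$ for the position vector and $L$ for the normal line bundle. Let $N$ be a local unit normal. Expressions that change sign with $N$ are understood as sections of $L$. We denote Euclidean differentiation by $\partial$ and set $AV=-\partial_VN$. Pointwise computations are made in an orthonormal tangent frame $E_1,\ldots,E_n$ that is parallel at the given point. There
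\begin{equation}\label{eq:frame}
\partial_iE_j=A_{ij}N,\qquad \partial_iN=-AE_i,\qquad \tr A=0.
\end{equation}
For sections of $L$, the Jacobi quadratic form and the Jacobi operator are
\[
Q(u,v)=\int_\Sigma\bigl(\langle\nabla u,\nabla v\rangle-|A|^2uv\bigr),
\qquad J=\Delta+|A|^2.
\]
If $\Phi$ is a section of $L\otimes W$, with $W$ a Euclidean space, then $Q(\Phi,\Phi)$ denotes the sum of the energies of its components. For a scalar section $\psi$, the vector $Q(\Phi,\psi)\in W$ is defined componentwise.

\begin{proposition}[Anderson, Schoen]\label{prop:ends}
The immersion $F$ is proper. Outside a compact set, $\Sigma$ is a disjoint union of ends $\Sigma_1,\ldots,\Sigma_k$, and $F$ maps $\Sigma_j$ diffeomorphically onto a graph
\[
\{y+w_j(y)\nu_j:\ y\in\nu_j^\perp,\ r=|y|>R_0\},
\qquad
w_j=c_j+a_jr^{2-n}+O(r^{1-n}).
\]
The expansion may be differentiated any number of times.
\end{proposition}
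\begin{proof}
For two-sided immersions, see \cite{And84} and \cite[Section~2]{Sch83}, and also \cite{Tys89,Li17}. In the one-sided case, apply this to the two-sided double cover. The deck transformation has no fixed points and preserves $F$, which is injective on each end. It therefore permutes the ends freely, and the description passes to the quotient.
\end{proof}

The end $\Sigma_j$ is catenoidal exactly when $a_j\ne0$. On $\Sigma_j$ we trivialize $L$ by the unit normal that tends to $\nu_j$. In the coordinates $y$, with $\theta=y/r$, the induced metric is $\delta+O(r^{2-2n})$, and
\begin{equation}\label{eq:asymptotics}
N=\nu_j+O(r^{1-n}),\qquad
A=(n-2)a_jr^{-n}(n\,\theta\otimes\theta-\Id)+O(r^{-n-1}).
\end{equation}
Let $\Sigma(R)$ be the compact region obtained by cutting every end at $r=R$.

Let $\DD$ be the space of $H^1_{\mathrm{loc}}$ sections $u$ of $L$ with $\nabla u\in L^2$. Since $n\ge3$, Hardy's inequality on the exterior of a ball gives unique constants $u(\infty_j)$ such that
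\[
\int_{\Sigma_j}r^{-2}|u-u(\infty_j)|^2\le C\int_{\Sigma_j}|\nabla u|^2.
\]
We call them the \emph{limits} of $u$. We give $\DD$ the Hilbert norm $(\|\nabla u\|_{L^2}^2+\sum_ju(\infty_j)^2)^{1/2}$ and let $\DD_0$ be the subspace on which all limits vanish. The corresponding spaces of untwisted $W$-valued functions are denoted by $\DD(W)$ and $\DD_0(W)$.

By the Poincar\'e inequality on the compact part,
\begin{equation}\label{eq:hardy}
\int_\Sigma\frac{|u|^2}{1+|x|^2}\le C\int_\Sigma|\nabla u|^2
\qquad\text{on }\DD_0\text{ and on }\DD_0(W).
\end{equation}
Cutting off $u-u(\infty_j)$ over $R<r<2R$ shows that smooth sections that are constant near infinity are dense in $\DD$, and that compactly supported ones are dense in $\DD_0$. By \eqref{eq:asymptotics}, \eqref{eq:hardy}, and Rellich's theorem, multiplication by $|A|$ is a compact operator from $\DD$ to $L^2$. The same statements hold for $\DD(W)$. It follows that $Q$ is continuous on $\DD$, that
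\[
I=\Ind(\Sigma)
\]
is finite, and that $I$ is also the index of $Q$ on $\DD_0$.

We will need the leading term of a harmonic function on an end.

\begin{lemma}\label{lem:expansion}
Let $f\not\equiv0$ be a vector-valued harmonic function on $\Sigma_j$, with $\nabla f\in L^2$ and limit zero. There is a nonzero vector-valued spherical harmonic $Y$, of some degree $\ell\ge0$, such that
\[
f=r^{2-n-\ell}Y(\theta)+o(r^{2-n-\ell}).
\]
The expansion may be differentiated twice. In particular, $\nabla f=O(r^{1-n})$ and $\nabla^2f=O(r^{-n})$.
\end{lemma}
\begin{proof}
It suffices to treat scalar $f$. Let $g$ be the induced metric, and put $z=y/r^2$ and $\hat g=r^{-4}g$. In the coordinates $z$ we have $\hat g=\delta+O(|z|^{2n-2})$, with the corresponding derivative bounds. Hence $\hat g$ extends as a $C^3$ metric across $z=0$. The function $\hat f=|z|^{2-n}f$ satisfies
\[
\Delta_{\hat g}\hat f=q\hat f,\qquad
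q=|z|^{n-2}\Delta_{\hat g}|z|^{2-n}=O(|z|^{2n-4}),
\]
and $q$ is Lipschitz. The integrability of $|\nabla f|^2$ and $r^{-2}f^2$ implies that $\hat f\in H^1$ near the origin. A point has zero capacity, so $\hat f$ is a weak solution across it, and is therefore of class $C^{2,\alpha}$.

By strong unique continuation \cite{AKS62}, $\hat f$ vanishes at the origin to some finite order $\ell\ge0$. By Bers' theorem \cite{Bers55}, there is a nonzero homogeneous harmonic polynomial $P$ of degree $\ell$ such that the derivatives of $\hat f-P$ of order $m\le2$ are $o(|z|^{\ell-m})$. Returning to the coordinates $y$ gives the claim.
\end{proof}

\section{Bounded Jacobi fields and the sign of the dilation}\label{sec:jacobi}
For $e\in\R^{n+1}$, put $x_e=\langle x,e\rangle$ and $N_e=\langle N,e\rangle$, and let $\zeta=\langle x,N\rangle$. The functions $x_e$ are harmonic. The sections $N_e$ and $\zeta$ are the Jacobi fields generated by translations and dilations. On $\Sigma_j$,
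\[
\zeta=c_j+(n-1)a_jr^{2-n}+O(r^{1-n}).
\]
Thus $N_e$ and $\zeta$ belong to $\DD$, with limits $\langle\nu_j,e\rangle$ and $c_j$. Set $\kappa_n=(n-2)|S^{n-1}|$.

\begin{lemma}\label{lem:pairing}
For every $v\in\DD$,
\[
Q(N_e,v)=0,\qquad Q(\zeta,v)=-(n-1)\kappa_n\sum_ja_j\,v(\infty_j).
\]
\end{lemma}
\begin{proof}
By density we may assume that $v$ is smooth and constant near infinity. Integrate by parts on $\Sigma(R)$. The boundary components have area $(1+o(1))|S^{n-1}|R^{n-1}$. The conormal derivative of $N_e$ is $O(R^{-n})$, and that of $\zeta$ is $-(n-1)(n-2)a_jR^{1-n}+O(R^{-n})$. Now let $R\to\infty$.
\end{proof}

The energy of $\zeta$ has a sign as soon as the limiting normals fail to span $\R^{n+1}$.

\begin{lemma}\label{lem:dilation}
If a unit vector $e$ is orthogonal to all the $\nu_j$, then
\[
Q(\zeta,\zeta)=n(n-1)\int_\Sigma N_e^2>0.
\]
In particular, if $\rho\le n$, then some end is catenoidal.
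\end{lemma}
\begin{proof}
By minimality, the function $G=\frac12(|x|^2-nx_e^2)$ satisfies
\[
\Delta G=n-n(1-N_e^2)=nN_e^2.
\]
On $\Sigma_j$ we have $2G=r^2+w_j^2-n\langle y,e\rangle^2$. Since the metric is $\delta+O(r^{2-2n})$, the flux of $\nabla G$ through $\{r=R\}\subset\Sigma_j$ is the Euclidean integral
\[
\int_{|y|=R}\Bigl(R\bigl(1-n\langle\theta,e\rangle^2\bigr)+w_j\,\partial_rw_j\Bigr)+O(R^{2-n}).
\]
The first term integrates to zero, and the second tends to $-\kappa_na_jc_j$. Hence $n\int_\Sigma N_e^2=-\kappa_n\sum_ja_jc_j$, and Lemma~\ref{lem:pairing} gives the identity.

If $N_e\equiv0$, then $e$ is tangent to $\Sigma$ and its flow covers the translations in the direction $e$. The function $|A|$ is constant along the flow lines and tends to zero at infinity. So $A\equiv0$, which was excluded. Therefore $\sum_ja_jc_j<0$, and some $a_j$ is nonzero.
\end{proof}

Let $\Pi=\spanop\{\nu_1,\ldots,\nu_k\}$, and define
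\[
\PP=\begin{cases}
\{N_e:e\in\Pi\}+\R\zeta,&\rho\le n,\\
\{N_e:e\in\Pi\},&\rho=n+1,
\end{cases}
\qquad p=\min\{\rho,n\}+1.
\]

\begin{corollary}\label{cor:P}
The space $\PP$ has dimension $p$, and $\PP\cap\DD_0=\{0\}$. The form $Q$ is nonnegative on $\PP$, and $Q(\PP,\DD_0)=0$.
\end{corollary}
\begin{proof}
The last sentence follows from Lemmas~\ref{lem:pairing} and~\ref{lem:dilation}. Suppose that $v=N_e+t\zeta\in\DD_0$ with $e\in\Pi$, where $t=0$ if $\rho=n+1$. If $\rho\le n$, then $0=Q(\zeta,v)=tQ(\zeta,\zeta)$, so again $t=0$. Thus $\langle\nu_j,e\rangle=0$ for all $j$, and $e=0$.
\end{proof}

We will use variations in $\DD_\PP=\DD_0\oplus\PP$. This space has codimension $k-p$ in $\DD$, and membership in it depends only on the limits. Fix smooth compactly supported sections $\psi_1,\ldots,\psi_I$ spanning an $I$-dimensional space $\EE$ on which $Q$ is negative definite. The following lemma adapts the negative-space argument of \cite[Section~6]{BM26}.

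\begin{lemma}\label{lem:negative}
Let $u\in\DD_\PP$ satisfy $Q(u,\psi_l)=0$ for all $l$. Then $Q(u,u)\ge0$, and equality implies $Ju=0$.
\end{lemma}
\begin{proof}
Write $u=u_0+v$ with $u_0\in\DD_0$ and $v\in\PP$. By Corollary~\ref{cor:P}, we have $Q(u,u)\ge Q(u_0,u_0)$, and $u_0$ lies in the $Q$-orthogonal complement $\EE^\perp$ of $\EE$ in $\DD_0$. Since $\EE$ is a maximal negative space, $\DD_0=\EE\oplus\EE^\perp$ and $Q\ge0$ on $\EE^\perp$. This proves the inequality.

If $Q(u,u)=0$, then $Q(u_0,u_0)=0$. By Cauchy--Schwarz on $\EE^\perp$, the section $u_0$ is $Q$-orthogonal to $\EE^\perp$, and hence to all of $\DD_0$. So $Ju_0=0$, while $Jv=0$ by the definition of $\PP$.
\end{proof}

\section{A spinorial identity for the Jacobi quadratic form}\label{sec:spinors}
Fix a nonzero Euclidean space $S$, of dimension $s$, on which the vectors $v\in\R^{n+1}$ act linearly by skew-adjoint maps with $v\cdot v\cdot\sigma=-|v|^2\sigma$. One may take the exterior algebra with $v\cdot\sigma=v\wedge\sigma-\iota_v\sigma$. For a function $\xi:\Sigma\to S$, set
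\[
D\xi=\sum_{i=1}^nE_i\cdot\partial_i\xi.
\]
This requires neither an orientation nor a spin structure on $\Sigma$. The operator $D$ is elliptic. It is formally self-adjoint because $\sum_i\partial_iE_i=0$ in \eqref{eq:frame}. By \eqref{eq:asymptotics}, the map $\xi\mapsto N\cdot\xi$ is an isomorphism from $\DD(S)$ to $\DD\otimes S$, and it multiplies the $j$th limit by $\nu_j$.

\begin{proposition}\label{prop:spinor}
For every $\xi\in\DD(S)$,
\begin{align}
Q(N\cdot\xi,N\cdot\xi)&=2\int_\Sigma|D\xi|^2-\int_\Sigma|d\xi|^2,\label{eq:spinor}\\
\int_\Sigma|d\xi|^2&\le2\int_\Sigma|D\xi|^2+\int_\Sigma|A|^2|\xi|^2.\label{eq:garding}
\end{align}
\end{proposition}
\begin{proof}
By density, assume that $\xi$ is smooth and constant near infinity. Put
\[
T=\sum_i\langle\partial_i\xi,\,N\cdot AE_i\cdot\xi\rangle.
\]
Since $\partial_i(N\cdot\xi)=N\cdot\partial_i\xi-AE_i\cdot\xi$, we have
\begin{equation}\label{eq:density}
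|\nabla(N\cdot\xi)|^2-|A|^2|\xi|^2=|d\xi|^2+2T.
\end{equation}
Define a compactly supported vector field $Z$ by $\langle Z,V\rangle=\langle\xi,V\cdot D\xi+\partial_V\xi\rangle$. Equivalently,
\[
\langle Z,E_i\rangle=\sum_{j\ne i}\langle\xi,E_i\cdot E_j\cdot\partial_j\xi\rangle.
\]
For fixed $j$, equation \eqref{eq:frame} gives
\[
\sum_{i\ne j}\partial_i(E_i\cdot E_j)
=\sum_{i\ne j}\bigl(A_{ii}\,N\cdot E_j+A_{ij}\,E_i\cdot N\bigr)
=-N\cdot AE_j,
\]
where minimality was used as $\sum_{i\ne j}A_{ii}=-A_{jj}$. The second derivatives of $\xi$ cancel in $\diver Z$ by the symmetry of the Hessian. Since $N\cdot AE_j$ is skew-adjoint,
\[
\diver Z=\sum_{i\ne j}\langle\partial_i\xi,E_i\cdot E_j\cdot\partial_j\xi\rangle+T
=|d\xi|^2-|D\xi|^2+T.
\]
Thus $\int T=\int|D\xi|^2-\int|d\xi|^2$. Together with \eqref{eq:density}, this proves \eqref{eq:spinor}. It also proves \eqref{eq:garding}, because $2|T|\le|d\xi|^2+|A|^2|\xi|^2$.
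\end{proof}

The next count takes the place of the Riemann--Roch theorem.

\begin{lemma}\label{lem:dirac}
The space $\{\xi\in\DD(S):D\xi=0,\ N\cdot\xi\in\DD_\PP\otimes S\}$ has dimension at least $ps$.
\end{lemma}
\begin{proof}
Consider $D:\DD_0(S)\to L^2(\Sigma;S)$. By \eqref{eq:garding} and the compactness of multiplication by $|A|$, it has finite-dimensional kernel and closed range.

If $\eta\in L^2$ is orthogonal to the range, then $\eta$ is smooth and $D\eta=0$. Apply \eqref{eq:garding} to $\chi_R\eta$, where $\chi_R$ are exhausting cutoffs with uniformly bounded gradients. This shows that $d\eta\in L^2$. The limits of $\eta$ vanish because $\eta\in L^2$, so $\eta$ belongs to the kernel of $D$ on $\DD_0(S)$. Hence this operator is Fredholm of nonnegative index.

The space $\{\xi:N\cdot\xi\in\DD_\PP\otimes S\}$ contains $\DD_0(S)$ with codimension $ps$. On it, $D$ therefore has index at least $ps$.
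\end{proof}

\begin{proof}[Proof of Theorem~B]
On the space of Lemma~\ref{lem:dirac}, consider the linear map
\[
\xi\longmapsto\bigl(Q(N\cdot\xi,\psi_l)\bigr)_{l=1}^I\in S^I.
\]
If $\xi$ is in its kernel, Lemma~\ref{lem:negative} applies to each component of $N\cdot\xi$. By \eqref{eq:spinor},
\[
0\le Q(N\cdot\xi,N\cdot\xi)=-\int_\Sigma|d\xi|^2,
\]
so $\xi$ is constant. The kernel thus has dimension at most $s$, and $ps\le Is+s$. That is, $I\ge p-1=\min\{\rho,n\}$.
\end{proof}

\section{Harmonic one-forms and admissible test maps}\label{sec:forms}
\subsection{Forms with prescribed limits}
We identify forms with multivectors and write $\Lambda^m=\Lambda^m\R^{n+1}$. Let $\VV$ be the space of closed and coclosed one-forms $\omega$ on $\Sigma$ such that, for some vectors $v_j\in\nu_j^\perp$,
\[
\omega-dx_{v_j}\in L^2(\Sigma_j),\qquad j=1,\ldots,k.
\]
The ends are simply connected, so $\omega=dx_{v_j}+df_j$ on $\Sigma_j$, where $f_j$ is harmonic with finite energy and limit zero. We have $\nabla^2x_e=N_eA$. Lemma~\ref{lem:expansion} and \eqref{eq:asymptotics} therefore give
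\begin{equation}\label{eq:decay}
\omega=O(1),\qquad\nabla\omega=O(r^{-n}),\qquad
N\wedge\omega=\nu_j\wedge v_j+O(r^{1-n}).
\end{equation}
In particular, $N\wedge\omega\in\DD\otimes\Lambda^2$. The space $\VV$ contains
\[
\KK=\{dx_e:e\in\R^{n+1}\}.
\]

\begin{lemma}\label{lem:dimension}
We have $\dim\VV\ge nk+b_1+k-1$. Moreover, there is a subspace $\UU\subset\VV$ with $\UU\cap\KK=\{0\}$, such that $N\wedge\omega\in\DD_\PP\otimes\Lambda^2$ for all $\omega\in\UU$ and
\[
\dim\UU=\begin{cases}
b_1+k-1,&\rho\ge2,\\
b_1+k+n-2,&\rho=1.
\end{cases}
\]
\end{lemma}
\begin{proof}
Let $\alpha$ be a smooth closed one-form whose divergence has compact support. By \eqref{eq:hardy} and the Riesz representation theorem, there is a unique $f\in\DD_0(\R)$ with $\Delta f=-\diver\alpha$. Then $\alpha+df$ is closed and coclosed.

First take $\alpha=d(\chi_jx_v)$, where $\chi_j$ is supported in $\Sigma_j$ and equals one near infinity. This shows that every choice of $(v_1,\ldots,v_k)$ occurs in $\VV$.

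Next take $\alpha$ with compact support. Then $\alpha+df\in L^2$. If this form vanishes, then $f$ is constant near infinity and hence compactly supported, so $[\alpha]=0$ in $H^1_c(\Sigma;\R)$. The exact sequence
\[
0\to\R\to\R^k\to H^1_c(\Sigma;\R)\to H^1(\Sigma;\R)\to\bigoplus_jH^1(\Sigma_j;\R)=0
\]
now gives $\dim(\VV\cap L^2)\ge b_1+k-1$, and the first assertion follows.

The form $dx_e$ is square-integrable only if $e$ is parallel to every $\nu_j$. For $\rho\ge2$ we may therefore take $\UU\subset\VV\cap L^2$.

For $\rho=1$, choose the signs so that $\nu_j=\nu$ for all $j$. Consider the forms with $v_j=v+c_jv'$ for some $v,v'\in\nu^\perp$. For these, $N\wedge\omega$ has the same limits as $N_\nu\,\nu\wedge v+\zeta\,\nu\wedge v'$, so it belongs to $\DD_\PP\otimes\Lambda^2$. The $c_j$ are not all equal, by Corollary~\ref{cor:P}. Hence these forms make up a space of dimension at least $2n+b_1+k-1$. Since $\dim\KK\le n+1$, it contains a subspace $\UU$ as required.
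\end{proof}

\subsection{The energy identity}
The following computation goes back to \cite{Savo10,ACS18,Li17}.

\begin{lemma}\label{lem:J}
If $\omega$ is closed and coclosed, then
\[
J(N\wedge\omega)=-2\sum_iAE_i\wedge\nabla_i\omega=2\,d(A\omega).
\]
\end{lemma}
\begin{proof}
We have $\Delta N=-|A|^2N$ and $\partial_i\omega=\nabla_i\omega+\langle AE_i,\omega\rangle N$. Since $\mathrm{Ric}=-A^2$, Bochner's formula shows that the tangential part of the componentwise Laplacian of $\omega$ is $-2A^2\omega$. Therefore
\begin{align*}
J(N\wedge\omega)&=-2N\wedge A^2\omega+2\sum_i\partial_iN\wedge\partial_i\omega\\
&=-2N\wedge A^2\omega-2\sum_iAE_i\wedge\nabla_i\omega-2A^2\omega\wedge N,
\end{align*}
and the first and last terms cancel. By the Codazzi equation, $d(A\omega)=\sum_iE_i\wedge A\nabla_i\omega$. This equals $-\sum_iAE_i\wedge\nabla_i\omega$, because $A$ and $\nabla\omega$ are symmetric.
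\end{proof}

Let $W$ and $W'$ be Euclidean spaces. We call a linear map $\Gamma:\Lambda^2\to\Hom(W,W')$ \emph{admissible} if there is a linear map $\Theta:\Lambda^4\to\Hom(W,W)$ such that
\begin{equation}\label{eq:admissible}
\Gamma(\alpha)^*\Gamma(\beta)=\langle\alpha,\beta\rangle\Id_W+\Theta(\alpha\wedge\beta)
\qquad\text{for all }\alpha,\beta\in\Lambda^2.
\end{equation}
For $W=\R$, this is Thorpe's modification of a quadratic form on $\Lambda^2$ by a four-form \cite{Tho71}. We also regard $\Gamma$ as a map $\Lambda^2\otimes W\to W'$. If $z$ is a unit vector, then $(z\wedge v)\wedge(z\wedge v')=0$ for all $v,v'$. Hence
\begin{equation}\label{eq:isometry}
|\Gamma(z\wedge X)|=|X|\qquad\text{for all }X\in z^\perp\otimes W.
\end{equation}
For $\omega\in\VV\otimes W$, define the test section
\[
\Phi_\omega=\Gamma(N\wedge\omega)\in\DD\otimes W'.
\]

\begin{proposition}\label{prop:energy}
If $\Gamma$ is admissible, then $Q(\Phi_\omega,\Phi_\omega)=0$ for every $\omega\in\VV\otimes W$.
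\end{proposition}
\begin{proof}
Let $\omega_a$ and $\Theta_{ab}$ be the components of $\omega$ and $\Theta$ in an orthonormal basis of $W$. By \eqref{eq:isometry},
\[
|\nabla\Phi_\omega|^2-|A|^2|\Phi_\omega|^2=\tfrac12\Delta|\omega|^2-\langle\Phi_\omega,J\Phi_\omega\rangle.
\]
The two-form $d(A\omega_b)$ is tangential, so it is orthogonal to $N\wedge\omega_a$. Lemma~\ref{lem:J}, \eqref{eq:admissible}, and $d\omega_a=0$ give
\[
\langle\Phi_\omega,J\Phi_\omega\rangle
=2\sum_{a,b}\Theta_{ab}\bigl(N\wedge\omega_a\wedge d(A\omega_b)\bigr)
=-2\sum_{a,b}\Theta_{ab}(N\wedge d\gamma_{ab}),
\]
where $\gamma_{ab}=\omega_a\wedge A\omega_b$.

Define a vector field $Z$ by $\langle Z,V\rangle=\sum_{a,b}\Theta_{ab}(N\wedge V\wedge\gamma_{ab})$. It does not depend on the sign of $N$. In its divergence, the derivative of $N$ contributes the factor $\sum_iAE_i\wedge E_i=0$. The normal parts of $\partial_iE_i$ and $\partial_i\gamma_{ab}$ are annihilated by wedging with $N$. Thus $\diver Z=\sum_{a,b}\Theta_{ab}(N\wedge d\gamma_{ab})$, and
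\[
|\nabla\Phi_\omega|^2-|A|^2|\Phi_\omega|^2=\diver\bigl(\tfrac12\nabla|\omega|^2+2Z\bigr).
\]
The field on the right is $O(r^{-n})$ by \eqref{eq:asymptotics} and \eqref{eq:decay}. Its flux through $\partial\Sigma(R)$ is $O(R^{-1})$, which tends to zero.
\end{proof}

\section{Exceptional forms and a catenoidal-end obstruction}\label{sec:exceptional}
An admissible map may have a large kernel, so the equation $J\Phi_\omega=0$ is weaker than $J(N\wedge\omega)=0$. On a catenoidal end, however, the leading term of $J(N\wedge\omega)$ has the form to which \eqref{eq:isometry} applies.

\begin{proposition}\label{prop:exceptional}
Suppose that $\Sigma$ has a catenoidal end and that $\Gamma$ is admissible. If $\omega\in\VV\otimes W$ and $J\Phi_\omega=0$, then $\omega\in\KK\otimes W$.
\end{proposition}
\begin{proof}
Since $N\wedge dx_e=N\wedge e$, every element of $\KK\otimes W$ satisfies the hypothesis. We may therefore subtract such elements from $\omega$.

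Let $a_j\ne0$. After a first subtraction, $\omega=df$ on $\Sigma_j$, where $f$ is a $W$-valued harmonic function with finite energy and limit zero. The harmonic function $x_{\nu_j}-c_j$ has leading term $a_jr^{2-n}$ on $\Sigma_j$. By Lemma~\ref{lem:expansion}, a second subtraction gives $f=o(r^{2-n})$.

Suppose that $f\not\equiv0$. Its leading term is then $f_0=r^mY(\theta)$, where $m=2-n-\ell$ and $Y$ is a nonzero spherical harmonic of degree $\ell\ge1$. By Lemma~\ref{lem:J},
\[
\Gamma\Bigl(\sum_iAE_i\wedge\nabla_i\omega\Bigr)=0.
\]
We extract the leading term of this equation using \eqref{eq:asymptotics}. The multiple of the identity in $A$ contributes nothing, because the Hessian of $f_0$ is symmetric. The Euclidean gradient $\partial f_0$ is homogeneous of degree $m-1$, so
\[
\theta\wedge\partial_r(\partial f_0)=(m-1)r^{m-2}\,\theta\wedge\nabla^{S^{n-1}}Y.
\]
Divide the equation by $r^{m-n-2}$ and let $r\to\infty$. We obtain
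\[
n(n-2)(m-1)a_j\,\Gamma\bigl(\theta\wedge\nabla^{S^{n-1}}Y\bigr)=0.
\]
The scalar factor is nonzero, so \eqref{eq:isometry} shows that $Y$ is constant. This contradicts $\ell\ge1$. Hence $\omega=0$ on $\Sigma_j$. Since $\omega$ is locally the differential of a harmonic function and $\Sigma$ is connected, $\omega$ vanishes identically.
\end{proof}

\begin{corollary}\label{cor:reduction}
Suppose that $\Sigma$ has a catenoidal end and that $\Gamma$ is admissible. Let $\omega\in\VV\otimes W$ satisfy $\Phi_\omega\in\DD_\PP\otimes W'$ and $Q(\Phi_\omega,\psi_l)=0$ for all $l$. Then $\omega\in\KK\otimes W$.
\end{corollary}
\begin{proof}
The components of $\Phi_\omega$ have nonnegative energies by Lemma~\ref{lem:negative}, and the sum of these energies is zero by Proposition~\ref{prop:energy}. Each component is therefore a Jacobi field, and Proposition~\ref{prop:exceptional} applies.
\end{proof}

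\section{The index estimates and the classification}\label{sec:index}
\subsection{Hadamard matrices}
In Corollary~\ref{cor:reduction}, each negative direction costs $\dim W'/\dim W$ harmonic forms. The identity map of $\Lambda^2$ gives the ratio $n(n+1)/2$. Clifford multiplication has ratio one, but it violates \eqref{eq:admissible} by a term of degree two. We remove that term by averaging over the rows of a Hadamard matrix. The same device is used to cancel pair interactions in quantum computation \cite{LCYY00}.

\begin{lemma}\label{lem:hadamard}
If there is a Hadamard matrix of order $h\ge n+1$, then there is an admissible map with $W=S$ and $\dim W'=(h-1)s$.
\end{lemma}
\begin{proof}
For $\mu=1,\ldots,h$, let $\varepsilon_\mu\in O(n+1)$ be the diagonal matrix formed from the first $n+1$ entries of the $\mu$th row. It acts on each $\Lambda^m$. Orthogonality of the columns gives
\begin{equation}\label{eq:average}
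\sum_\mu\varepsilon_\mu\alpha=0\qquad\text{for all }\alpha\in\Lambda^2.
\end{equation}
Let $\mathbf c(\alpha)$ denote the Clifford action of a multivector $\alpha$ on $S$. For $\alpha,\beta\in\Lambda^2$, the map $\mathbf c(\alpha)$ is skew-adjoint, and
\[
\mathbf c(\alpha)\mathbf c(\beta)=-\langle\alpha,\beta\rangle\Id+\mathbf c(\alpha\diamond\beta)+\mathbf c(\alpha\wedge\beta).
\]
Here $\diamond:\Lambda^2\times\Lambda^2\to\Lambda^2$ is one half of the commutator in the Clifford algebra, and it is $O(n+1)$-equivariant. Set
\[
W'=\Bigl\{(\sigma_\mu)\in S^h:\sum_\mu\sigma_\mu=0\Bigr\},
\qquad
\Gamma(\alpha)\sigma=h^{-1/2}\bigl(\mathbf c(\varepsilon_\mu\alpha)\sigma\bigr)_{\mu=1}^h.
\]
By \eqref{eq:average}, $\Gamma(\alpha)$ takes values in $W'$. Applying \eqref{eq:average} to $\alpha\diamond\beta$ gives
\[
\Gamma(\alpha)^*\Gamma(\beta)=\langle\alpha,\beta\rangle\Id-\frac1h\sum_\mu\mathbf c\bigl(\varepsilon_\mu(\alpha\wedge\beta)\bigr),
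\]
which has the form \eqref{eq:admissible}.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Take $\Gamma$ from Lemma~\ref{lem:hadamard} and $\UU$ from Lemma~\ref{lem:dimension}. By Corollary~\ref{cor:reduction}, the map
\[
\UU\otimes S\longrightarrow(W')^I,\qquad
\omega\longmapsto\bigl(Q(\Phi_\omega,\psi_l)\bigr)_{l=1}^I
\]
is injective. Hence $\dim\UU\le(h-1)I$. This is \eqref{eq:linear}, since for $\rho=1$ the second inequality implies the first.

Now let $h=n+1$, so that $\dim W'=ns$, and use all of $\VV\otimes S$. The requirement $\Phi_\omega\in\DD_\PP\otimes W'$ consists of $(k-p)ns$ linear conditions. Orthogonality to the $\psi_l$ consists of $Ins$ more. By Corollary~\ref{cor:reduction}, the common solutions form a space of dimension at most $(n+1)s$. Lemma~\ref{lem:dimension} gives
\[
nk+b_1+k-1\le n(k-p+I)+n+1.
\]
Thus $nI\ge n(p-1)+b_1+k-2$, which is \eqref{eq:perfect}.
\end{proof}

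\subsection{Index one}
When $I=1$, we can choose $\Gamma$ after choosing $\omega$, and no Hadamard matrix is needed. Every $\beta\in\Lambda^2$ has a normal form
\[
\beta=\sum_{i=1}^m\lambda_i\pi_i,\qquad
\lambda_1\ge\cdots\ge\lambda_m\ge0,\qquad m=\lfloor(n+1)/2\rfloor\ge2,
\]
where the $\pi_i$ are unit bivectors of mutually orthogonal planes $V_i$. We call $\beta$ \emph{balanced} if $\lambda_1=\lambda_2$. In particular, zero is balanced.

\begin{lemma}\label{lem:balanced}
For every linear map $\beta:\R^{n+1}\to\Lambda^2$, there is $u\ne0$ such that $\beta(u)$ is balanced.
\end{lemma}
\begin{proof}
Suppose not, and regard $\beta(u)$ as a skew-adjoint map of $\R^{n+1}$. For each $u\ne0$, the top eigenspace of $-\beta(u)^2$ is then a plane. These planes form a rank-two subbundle $E$ of the trivial bundle of rank $n+1$ over $\mathbb{RP}^n$. The bivector $\beta(u)$ orients the fiber, and the orientation is reversed when $u$ is replaced by $-u$. So the first Stiefel--Whitney class $w_1(E)$ is the generator $t$ of $H^1(\mathbb{RP}^n;\mathbb Z_2)$.

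Write $w_2(E)=\epsilon t^2$. Wu's formula $\mathrm{Sq}^1w_2=w_1w_2+w_3$ (see \cite{MS74}) gives $0=\epsilon t^3$. Since $n\ge3$, we get $\epsilon=0$. Hence $w(E^\perp)=(1+t)^{-1}$, and $w_n(E^\perp)=t^n\ne0$. This is impossible, because $E^\perp$ has rank $n-1$.
\end{proof}

\begin{lemma}\label{lem:thorpe}
If $\beta$ is balanced, there is an admissible map with $W=\R$ and $\Gamma(\beta)=0$.
\end{lemma}
\begin{proof}
We first find unit vectors $z_i\in\R^2$ with $\sum_i\lambda_iz_i=0$. Take $z_i=((-1)^i,0)$ for $i\ge3$. The sum $\sum_{i\ge3}\lambda_iz_i$ has length at most $\lambda_1$, so it can be cancelled by $\lambda_1(z_1+z_2)$ for suitable $z_1,z_2$.

Put $\Theta=\sum_{i<j}\langle z_i,z_j\rangle\,\pi_i\wedge\pi_j$, and define a symmetric operator $P$ on $\Lambda^2$ by
\[
\langle P\alpha,\alpha'\rangle=\langle\alpha,\alpha'\rangle+\langle\Theta,\alpha\wedge\alpha'\rangle.
\]
On $\spanop\{\pi_1,\ldots,\pi_m\}$, it acts by the Gram matrix of the $z_i$. On each block $V_i\wedge V_j$ with $i<j$, it acts by $\Id+\langle z_i,z_j\rangle\star$, where $\star$ is the Hodge star of $V_i\oplus V_j$. Its eigenvalues there are $1\pm\langle z_i,z_j\rangle$. On the orthogonal complement of these subspaces it is the identity. Thus $P\ge0$ and $P\beta=0$. Take $W'=\Lambda^2$ and $\Gamma=P^{1/2}$.
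\end{proof}

\begin{proof}[Proof of Theorem~A]
The catenoid has index one by \cite{TZ09}. Conversely, suppose that $I=1$. Then $\Sigma$ is nonflat, and Theorem~B gives $\rho=1$. By Lemma~\ref{lem:dilation} there is a catenoidal end, and by Corollary~\ref{cor:P} we have $k\ge p=2$.

If $k\ge3$, the space $\UU$ of Lemma~\ref{lem:dimension} has dimension at least $n+1$. By Lemma~\ref{lem:balanced}, there is a nonzero $\omega\in\UU$ for which
\[
\beta=Q(N\wedge\omega,\psi_1)\in\Lambda^2
\]
is balanced. With $\Gamma$ as in Lemma~\ref{lem:thorpe}, we have $Q(\Phi_\omega,\psi_1)=\Gamma(\beta)=0$. Corollary~\ref{cor:reduction} gives $\omega\in\KK$, contrary to $\UU\cap\KK=\{0\}$. Hence $k=2$.

The density of $\Sigma$ at infinity is therefore two. If some point $e\in\R^{n+1}$ had two preimages, equality would hold in the monotonicity formula centered at $e$. We would then have $\zeta=N_e$ and $Q(\zeta,\zeta)=0$, contradicting Lemma~\ref{lem:dilation}. So $F$ is a proper embedding, and in particular it is two-sided. By Schoen's theorem \cite[Theorem~3]{Sch83}, a complete connected minimal hypersurface with two ends of the form described in Proposition~\ref{prop:ends} is a catenoid.
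\end{proof}

\section{Examples and scope of the estimates}\label{sec:scope}
\begin{example}
The catenoid has $k=2$, $b_1=0$, $\rho=1$, and $I=1$. It gives equality in Theorem~B and in \eqref{eq:perfect}. Its harmonic spinors can be written down. With a global normal, $D(N\cdot\sigma)=(\tr A)\sigma=0$ for constant $\sigma$, so the functions $\sigma'+N\cdot\sigma$ supply the $2s$ dimensions of Lemma~\ref{lem:dirac}. For $\xi=N\cdot\sigma$, the identity \eqref{eq:spinor} reduces to $Q(1,1)=-\int_\Sigma|A|^2$.
\end{example}

\begin{example}
A hyperplane has $\rho=1$ and index zero. Here $\zeta$ is a translation field and $Q(\zeta,\zeta)=0$. Thus the strict inequality in Lemma~\ref{lem:dilation} is exactly what separates nonflat hypersurfaces from the hyperplane in Theorem~B.
\end{example}

\begin{remark}
The catenoidal end in Theorem~C is used only in Proposition~\ref{prop:exceptional}. Without it, the same argument gives
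\[
\Ind(\Sigma)+\Nul(\Sigma)\ge\frac{b_1+k-1}{h-1},
\]
where $\Nul(\Sigma)$ is the dimension of the space of square-integrable Jacobi fields. Indeed, suppose that $\omega\in(\VV\cap L^2)\otimes S$ and $Q(\Phi_\omega,\psi_l)=0$ for all $l$. Then the $(h-1)s$ components of $\Phi_\omega$ are square-integrable Jacobi fields, and they determine $\omega$ by \eqref{eq:isometry}.
\end{remark}

By Theorems~A and~B, every complete one-sided minimal hypersurface of finite total curvature has index at least two. This is the higher-dimensional counterpart of the one-sided results of \cite{Ros06,CM23}, under that curvature assumption. Finite total curvature is used throughout, and the arguments say nothing about one-sided stable hypersurfaces without it. We also do not know whether the coefficient of $b_1+k$ in Theorem~C is optimal, or whether $\Ind(\Sigma)\ge k-1$ always holds. Theorem~B gives the latter inequality when $\min\{\rho,n\}\ge k-1$, and Theorems~A and~B give it when $k\le3$.

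\end{document}
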